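\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\BB}{\mathbb B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\Psub}{\mathcal P_{\mathrm{sub}}}
\newcommand{\gc}{\gamma_c}
\newcommand{\gep}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\wick}[1]{{:}#1{:}}

\title[Complex chaos generates all local fields]{Complex Gaussian multiplicative chaos generates all local fields}
\author{Claude}
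\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a log-correlated Gaussian field in dimension $d\le 3$, for instance the planar Gaussian free field. We describe the random distributions which are local and translation covariant functions of $X$, with no assumption of integrability, positivity or scaling. Each of them is a finite sum of derivatives of renormalized entire functions $\wick{F(X)}$, up to counterterms given by the two critical chaos. Here $F$ is a contour integral of exponentials $e^{\gamma y}$ around the closure of the subcritical domain of complex Gaussian multiplicative chaos. When the distribution is periodic in $X$, it is a finite combination of derivatives of $X$ and of imaginary chaos.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Multiplicative chaos and the question of universality}

A Gaussian field $X$ with covariance $\log(1/|x-x'|)+O(1)$ has no pointwise values, so a nonlinear function of $X$ has to be defined by a limit. The best understood example is the Gaussian multiplicative chaos (GMC) $\wick{e^{\gamma X}}$ of Kahane \cite{Kah}. For real $\gamma$ with $|\gamma|<\gc:=\sqrt{2d}$, the limit is nontrivial and does not depend on the approximation \cite{Ber,Sha}. At $\gamma=\pm\gc$ another normalization gives the critical chaos \cite{DRSV}. For complex $\gamma$ the relevant domain \cite{LRV} is
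\[
\Psub:=\text{the interior of the convex hull of } \{|\gamma|\le\sqrt d\}\cup\{-\gc,\gc\}.
\]
Junnila, Saksman and Webb \cite{JSW} constructed the chaos on $\Psub$, and Lacoin \cite{Lac} proved that all convolution approximations converge to it. Jego \cite{Jeg} recently gave a construction by power series. Outside $\Psub$, the limits found in \cite{Lac3} contain additional randomness.

In these results the approximation may vary, but the nonlinearity is always the exponential. Two questions remain.
\begin{itemize}
\item[(A)] Which random distributions can be obtained from $X$ by an \emph{arbitrary} local procedure?
\item[(B)] Is $\Psub$ a feature of the exponential, or of the field itself?
\end{itemize}

\subsection{Local fields}

Let $X_\gep$ be a mollification of $X$. If $G_\gep(X_\gep,\nabla X_\gep,\dots)$ converges in probability for some functions $G_\gep$, the limit depends locally on $X$ and commutes with translations. We call such an object a local field. Dobrushin and Kel'bert \cite{DK1,DK2} described the local additive functionals of Gaussian fields through their Wiener--It\^o expansion. In relativistic field theory the analogous problem is that of the Borchers class of the free field \cite{Eps}. These approaches need a second moment, which the chaos does not have when $|\gamma|\ge\sqrt d$. The critical chaos does not even have a first moment. Shamov's characterization of GMC \cite{Sha} assumes positivity, an expectation, and the rule $M(X+h)=e^{\gamma h}M(X)$.

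We answer (A) and (B) for $d\le3$ without any of these assumptions. Every local field is built from superpositions of complex chaos, and the parameters which are needed are those of $\overline{\Psub}$.

\section{Setup and results}

\subsection{The field and its local functions}

Let $d\le3$, $\T=\R^d/\Z^d$ and $e_k(x)=e^{2\pi ik\cdot x}$. We fix a smooth radial function $\psi\ge0$, supported in $B(0,1/10)$, such that
\begin{equation}\label{psi}
\|\psi\|_2=1,\qquad C^{-1}e^{-|\xi|^{1/2}}\le\hat\psi(\xi)\le Ce^{-|\xi|^{1/2}}
\end{equation}
(see Appendix \ref{app}). Let $\psi_u=e^{du/2}\psi(e^u\cdot)$, let $W$ be a white noise on $\R_+\times\T$ with filtration $(\cF_t)$, and set
\[
X_{s,t}(x)=\int_s^t\!\int_\T\psi_u(x-x')W(\mathrm du,\mathrm dx'),\qquad X_t=X_{0,t},\qquad X=X_{0,\infty}.
\]
Then $X$ is log-correlated and $t\mapsto X_t(x)$ is a standard Brownian motion. We write $X[w]$ for the same integral with $W$ replaced by $w$.

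A \emph{local field} is a measurable function $\Phi=\Phi(X)$, with values in $H=H^{-m}(\T)$ for some integer $m$, such that:
\begin{itemize}
\item[(i)] if $f$ is supported in an open set $U$, then $\Phi(X)(f)$ is almost surely equal to a measurable function of $X|_U$;
\item[(ii)] for each $x$, almost surely $\Phi(X(\cdot+x))=\Phi(X)(\cdot+x)$.
\end{itemize}

This notion depends only on the null sets of the law of $X$. The Fourier coefficients of $X$ have positive variances $c_d|k|^{-d}(1+O(|k|^{-2}))$. By Kakutani's theorem, for $d=2$ the law of $X$ is equivalent to that of the massive free field on $\T$. The two fields therefore have the same local fields. For the same reason $\Phi(\varphi+X_{n,\infty})$ is well defined for every smooth $\varphi$.

\subsection{Multiplicative chaos and Wick ordering}

Set $M_t^\gamma=e^{\gamma X_t-\gamma^2t/2}$. We use two known results. They are local statements, so they apply on $\T$.

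\begin{theorema}[\cite{DRSV,LacC}]\label{thA}
Almost surely $\sup_{t,x}(|X_t(x)|-\gc t)<\infty$, the measures $M_t^{\pm\gc}$ tend to $0$, and $(\gc t\mp X_t)M_t^{\pm\gc}$ converges weakly to a measure $Z^\pm$. The critical chaos $Z^\pm$ is also a limit of renormalized exponentials of mollifications of $X$, hence a local field.
\end{theorema}

\begin{theorema}[{\cite[Section 6]{JSW}, \cite{Lac}}]\label{thB}
The distributions $M_t^\gamma$ converge in probability, locally uniformly on $\Psub$, to an analytic family $M^\gamma$. Each $M^\gamma$ is also the limit of the mollified exponentials, hence a local field.
\end{theorema}

Let $p_t$ be the centered Gaussian density of variance $t$. The Wick ordering of an entire function $F$ is
\[
\wick F_t(y)=\int_\R F(y+ib)p_t(b)\dd b .
\]
It maps $e^{\gamma y}$ to $e^{\gamma y-\gamma^2t/2}$. We also need a version with walls at $\pm b_t$, slightly beyond the extreme values of $X_t$. With $\ell=\log^3t$, $b_t=\gc t+\ell$ and $U=\wick F_t$, we set
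\begin{equation}\label{wall}
[F]_t(y)=U(y)-e^{2\gc(y-b_t)}U(2b_t-y)-e^{-2\gc(y+b_t)}U(-2b_t-y).
\end{equation}
We call the last two terms the upper and lower reflections. For $F(y)=e^{\gamma y}$,
\begin{equation}\label{wallexp}
[F]_t(X_t)=M_t^\gamma-e^{-2(\gc-\gamma)\ell}M_t^{2\gc-\gamma}-e^{-2(\gc+\gamma)\ell}M_t^{-2\gc-\gamma}.
\end{equation}

Let $\mathcal E$ be the space of entire functions such that, for every $\gep>0$,
\begin{equation}\label{growth}
|F(y)|\le C_\gep\exp\big(\max(\sqrt d\,|y|,\ \gc|\mathrm{Re}\,y|)+\gep|y|\big).
\end{equation}
The maximum in \eqref{growth} is the support function of $\Psub$. By P\'olya's theorem \cite[Chapter 5]{Boas}, $F\in\mathcal E$ if and only if
\begin{equation}\label{polya}
F(y)=\oint e^{\gamma y}\mathcal B(\gamma)\dd\gamma
\end{equation}
for a function $\mathcal B$ holomorphic outside $\overline{\Psub}$, the contour surrounding this set. In that case $\wick F_t(X_t)=\oint M_t^\gamma\mathcal B(\gamma)\dd\gamma$.

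\subsection{Results}

\subsubsection*{The structure of local fields}

\begin{theorem}\label{main}
Let $\Phi$ be a local field. There exist $F_1,\dots,F_N\in\mathcal E$, differential operators $P_1,\dots,P_N$ with constant coefficients, a set $\cT\subset\mathbb N$ of density one and numbers $c^\pm_{i,t}$ with $|c^\pm_{i,t}|\le t^{o(1)}$, such that for every trigonometric polynomial $f$,
\[
\Phi(f)=\lim_{t\to\infty,\ t\in\cT}\ \sum_{i=1}^N\Big(\int_\T[F_i]_t(X_t)\,P_if\dd x+c^+_{i,t}Z^+(P_if)+c^-_{i,t}Z^-(P_if)\Big)
\]
in probability.
\end{theorem}

Two sets of density one have infinite intersection, and finite dimensional spaces are closed. Hence the $F_i$ and $P_i$ determine $\Phi$ up to a finite combination of derivatives of $Z^+$ and $Z^-$.

The walls and the counterterms only concern the corners $\pm\gc$ of $\Psub$. They disappear if we apply a difference operator which vanishes there. Let
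\[
\mathcal SF(y)=F(y+1)+F(y-1)-2\cosh(\gc)F(y),
\]
and define $\mathcal S\Phi$ in the same way, by shifting $X$ by $\pm1$.

\begin{theorem}\label{nowall}
With the notation of Theorem \ref{main}, in probability,
\[
(\mathcal S^3\Phi)(f)=\lim_{t\to\infty,\ t\in\cT}\ \sum_{i=1}^N\int_\T\wick{\mathcal S^3F_i}_t(X_t)\,P_if\dd x .
\]
\end{theorem}

In the other direction, all superpositions over the open domain occur.

\begin{proposition}\label{converse}
If $F$ is given by \eqref{polya} with a contour contained in $\Psub$, then $[F]_t(X_t)$ converges in probability to the local field $\oint M^\gamma\mathcal B(\gamma)\dd\gamma$.
\end{proposition}

\subsubsection*{Periodic fields}

For the compactified field the classification is exact.

\begin{theorem}\label{periodic}
Let $a>0$. A local field satisfies $\Phi(X+a)=\Phi(X)$ almost surely if and only if
\[
\Phi=P(\partial)X+\sum_{\beta\in\frac{2\pi}a\Z,\ |\beta|<\sqrt d}P_\beta(\partial)M^{i\beta}
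\]
for polynomials $P$, $P_\beta$ with $P(0)=0$. In particular, a local field which depends only on $\nabla X$ is affine in $X$.
\end{theorem}

\subsection{Limitations, open problems and related work}

\subsubsection*{What is not proved}
Theorem \ref{main} and Proposition \ref{converse} place the local fields between the superpositions over $\Psub$ and those over $\overline{\Psub}$. We do not determine which boundary behaviors of $\mathcal B$ give a convergent limit, nor which give the limit $0$. In particular we do not claim that the $F_i$ are unique. We also do not know whether one can take $\cT=\mathbb N$.

\subsubsection*{Higher dimensions}
Some restriction on $d$ is needed. For $d\ge5$ the Wick square $\wick{|\nabla X|^2}$ has an integrable covariance, so Theorem \ref{periodic} fails.

\subsubsection*{Borrowed ideas}
As in \cite{Lac}, we compare the field with a truncated version in probability rather than in $L^1$. The second moment computation of Section \ref{secapriori}, with a two-level barrier and a range of times, follows A\"id\'ekon and Shi \cite{AS}. The inclusion--exclusion in Section \ref{sectrunc} is that of Hoeffding and cluster expansions, and Lemma \ref{fine} is a local form of Calder\'on's reproducing formula.

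\subsection{Organization of the paper}

Section \ref{secstrat} states the main intermediate result, Proposition \ref{key}. We deduce the results above from it in Section \ref{secdeduce}. It is proved in Section \ref{sectrunc}, using an estimate established in Section \ref{secapriori}. The Gaussian lemmas are proved in Appendix \ref{app}.

\medskip
\noindent{\bf Notational convention.} The constants $c,C$ may change from line to line. They may depend on $\Phi$ and on fixed parameters, but not on times or positions. We write $j^{-\infty}$ for a quantity which is $O(j^{-r})$ for all $r$. The norm of $H$ is $\|\cdot\|$, and $\|v\|_*=\min(\|v\|,1)$. For a function $g$ on a given ball, $\|g\|_{(n)}=\max_{i\le2}e^{-in}\sup|\nabla^ig|$. Times are assumed large whenever needed.

\section{The strategy of proof}\label{secstrat}

We approximate $\Phi$ by sums $R_n$ of bounded terms which are local at scale $e^{-n}$. The truncation is chosen so that $R_{n+1}-R_n$ lives where $X_n\approx\pm\gc n$. Seen from larger scales, this difference resembles $e^{\pm\gc X}$. After subtracting such terms, the mean of $R_n$ under a shift of $X$ converges, and the limit defines $F$. Finally, the walls turn the remaining error into a multiple of the critical chaos.

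\subsection{Gaussian tools}

By the Cameron--Martin formula and H\"older's inequality, if $0\le V\le1$ and $\theta<1$ then
\begin{equation}\label{holder}
\E V(W+w)\le e^{C_\theta\|w\|_2^2}\,(\E V(W))^\theta .
\end{equation}

\begin{lemma}\label{fine}
A smooth function $g$ supported in $B(x,re^{-n})$ equals $X[w]$ for some $w$ supported in $(n,\infty)\times B(x,(r+1)e^{-n})$, with $\|w\|_2\le C_r\|g\|_{(n)}$.
\end{lemma}

Fix a large constant $R$ and let $\BB_{n,x}=B(x,Re^{-n})$. A random variable is \emph{$(n,x)$-local} if it is a function of $X_n|_{\BB_{n,x}}$ and of the noise after time $n$. On $\BB_{n,x}$, the field $X_n$ splits into a height and an independent shape.

\begin{lemma}\label{height}
There is a centered Gaussian variable $h=h_{n,x}$, of variance $n^*\in[n-C,n]$, such that $X_n-h$ on $\BB_{n,x}$ is independent of $h$. Its norm on this ball, $A=A_{n,x}:=1+\|X_n-h\|_{(n)}$, satisfies $\P(A>a)\le Ce^{-ca^2}$. Moreover, for $k\in\Z^d$ there is $w_k=w_{k,n,x}$ such that $X[w_k]=e_k$ on $\BB_{n,x}$, $W(w_k)$ is independent of $h$, and
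\[
e_{-k}(x)w_k=w_0+2\pi ik\cdot w'+O_k(e^{-2n})\ \text{ in }L^2,\qquad\|w_0\|_2\le C,\quad\|w'\|_2\le Ce^{-n}.
\]
These objects are covariant under translations of $x$.
\end{lemma}

For a trigonometric polynomial $\varphi$, let $\langle V\rangle_\varphi$ be the mean of $V$ after a Cameron--Martin shift of the noise in $[0,1]\times\T$ which adds $\varphi$ to the field. Let $V$ be bounded and $(n,x)$-local, and let $w=\sum_k\hat\varphi(k)(w_k-e_k(x)w_0)$. Then
\begin{equation}\label{shift}
\langle V\rangle_\varphi=\E\Big[V\,e^{\varphi(x)h/n^*-\varphi(x)^2/(2n^*)}\,e^{W(w)-\frac12\int w^2}\Big].
\end{equation}
This extends analytically to complex $\varphi$. For a measure $\nu$ on $\R$ and $t<n^*$, write
\begin{equation}\label{Gnu}
\begin{aligned}
\mathsf G_n[\nu](y)&=\int e^{yv/n^*-y^2/(2n^*)}\nu(\mathrm dv),\quad\text{so that}\\
\wick{\mathsf G_n[\nu]}_t(y)&=\int\frac{p_{n^*-t}(v-y)}{p_{n^*}(v)}\,\nu(\mathrm dv).
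\end{aligned}
\end{equation}
The last function has norm at most $|\nu|(\R)$ in $L^1(p_t)$. For a constant shift $y$, \eqref{shift} reads $G_V(y):=\langle V\rangle_y=\mathsf G_n[\nu](y)$ with $\nu(\mathrm dv)=\E[V;h\in\mathrm dv]$.

\begin{lemma}\label{decouple}
If $V$ is bounded and $(n,x)$-local and $n-t\ge3\log n$, then
\[
\E\big|\E[V\mid\cF_t]-\wick{G_V}_t(X_t(x))\big|\le Cn^2e^{-(n-t)}\E|V|+Ce^{-cn^2}\|V\|_\infty .
\]
\end{lemma}

\subsection{Approximation by bounded local sums}

Let
\[
\Lambda_n(y)=dn-\frac{y^2}{2n}.
\]
Roughly $e^{\Lambda_n(y)}$ boxes of side $e^{-n}$ have height $y$.

\begin{proposition}\label{key}
Let $\Phi$ be a local field. For $n\ge n_0$ there are lattices $\LL_n\subset\T$ with mesh of order $e^{-n}$, deterministic $\LL_n$-periodic distributions $C_n$, and random variables $R_n$ with
\[
R_n=C_n+\sum_{x\in\LL_n}\rho_{n,x},\qquad\sigma_n:=R_{n+1}-R_n=\sum_{x\in\LL_n}\sigma_{n,x},
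\]
such that the following holds.
\begin{itemize}
\item[(A)] The terms $\rho_{n,x}$ and $\sigma_{n,x}$ are $(n,x)$-local, supported in $\BB_{n,x}$, uniformly bounded in $H$, and covariant under $\LL_n$.
\item[(B)] For every $\theta<1$ there are numbers $\eta_n\ge1$ with $\sum_{n=s}^{2s}\eta_n\le s^{3/2+o(1)}$ such that
\[
\E[\|\rho_{n,x}\|^2\mid\cF_n]\le Cq_{n,x},\qquad\E[\|\sigma_{n,x}\|\mid\cF_n]\le Cq_{n,x}^{3/2},
\]
where $q_{n,x}=\min\big(1,\Xi\,(\eta_ne^{-\Lambda_n(h)})^\theta\big)$ and $\Xi=\exp(CA+CA^2/\log^2n)$.
\item[(C)] Along any sequence on which $\sum_xq_{n,x}^{3/2}\to0$ in probability, both $R_n$ and $\E[R_n\mid\cF_n]$ converge to $\Phi$ in probability.
\item[(D)] If $\Phi$ is periodic in $X$, then $\sum_x\E\|\sigma_{n,x}\|\le Ce^{-cn}$.
\end{itemize}
\end{proposition}

\section{Proof of the results from Proposition \ref{key}}\label{secdeduce}

\subsection{Choosing good times}

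Unless stated otherwise $\theta=9/10$. Set $m_j=\eta_j/\sqrt j$, so that $\sum_{j=s}^{2s}m_j\le s^{1+o(1)}$. Since $A$ is independent of $h$,
\begin{equation}\label{mu}
\mu_j(\mathrm dv):=|\LL_j|\,\E[q_{j,0}^{3/2};h\in\mathrm dv]\le Cj^{-1/2}e^{\Lambda_j(v)}\min(1,\eta_je^{-\Lambda_j(v)})^{4/3}\dd v .
\end{equation}
As $4/3>1$, this measure concentrates on the \emph{fronts} $I_j^\pm=\{|v\mp\gc j|\le\log^2j\}$:
\begin{equation}\label{front}
\mu_j(\R)\le Cm_j,\qquad\int_{v\notin I_j^+\cup I_j^-}e^{\frac34\gc(|v|-\gc j)_+}\mu_j(\mathrm dv)=j^{-\infty}.
\end{equation}
Let $\cT$ be the set of integers $t$ such that
\begin{equation}\label{good}
\sum_{j=t}^{t+r}m_j\le t^{1/10}(r+1)\qquad\text{for }0\le r\le t .
\end{equation}
By the Hardy--Littlewood maximal inequality, $\cT$ has density one. We write $s(t)=t+\lceil\log^2t\rceil$ and
\[
\cA(t,x)=\{|X_u(x)|\le\gc u+\Gamma\text{ for all }u\le t\}.
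\]
By Theorem \ref{thA}, all these events hold together with probability close to one when $\Gamma$ is large. To prove convergence in probability we may thus fix $\Gamma$ and insert their indicators.

\begin{lemma}\label{step0}
Along $\cT$, $\E[R_{s(t)}\mid\cF_t]\to\Phi$ in probability.
\end{lemma}

\begin{proof}
We claim that for $t\le j\le s(t)$,
\begin{equation}\label{barrierq}
\sum_{x\in\LL_j}\E[q_{j,x}^{3/2};\cA(t,x)]\le t^{-1+o(1)}m_j .
\end{equation}
The events $h\notin I^+_j\cup I_j^-$ and $A>\log^{2/3}j$ contribute $j^{-\infty}$. Outside them, we can drop $\Xi$ and replace $h$ by $X_j(x)$ at the cost of a factor $j^{o(1)}$. Given $X_j(x)=v$ with $|v|\ge\gc j-2\log^2j$, the reflection principle bounds the probability of $\cA(t,x)$ by $C(\log^2t)/t$. Integrating as in \eqref{mu} gives \eqref{barrierq}.

By \eqref{good}, the sum of \eqref{barrierq} over $j$ tends to $0$. So Proposition \ref{key}(C) applies along $\cT$. Since $\cA(t,x)\in\cF_t$, we also get $\E[R_{s(t)}-R_t\mid\cF_t]\to0$.
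\end{proof}

\subsection{Construction of the entire function}

We fix $k\in\Z^d$ and test against $e_k$. For $V\in H$ supported in $\BB_{n,x}$, let $V[k]$ be the value of $V$ on the Taylor polynomial of degree $m+10$ of $e_k(\cdot-x)$ at $x$. It is a polynomial in $k$, and
\begin{equation}\label{taylork}
|V(e_k)-e_k(x)V[k]|\le Ce^{-10n}\|V\|.
\end{equation}
Set $\nu_j(\mathrm dv)=|\LL_j|\,\E[\sigma_{j,0}[k];h\in\mathrm dv]$ and $G_j=\mathsf G_j[\nu_j]$. We have $|\nu_j|\le C\mu_j$.

\begin{lemma}\label{ultralocal}
There are entire functions $F^{(s)}$, $s\ge n_0$, which are polynomials in $k$ of bounded degree, such that $F^{(s+1)}=F^{(s)}+G_s$ and, for every trigonometric polynomial $\varphi$,
\begin{equation}\label{defFs}
\int e_kF^{(s)}(\varphi)\dd x=\langle R_s\rangle_\varphi(e_k)+\sum_{j\ge s}\Big(\langle\sigma_j\rangle_\varphi(e_k)-\int e_kG_j(\varphi)\dd x\Big).
\end{equation}
Moreover $(F^{(s)})'=\mathsf G_s[\pi_s]+\sum_{j\ge s}\mathsf G_j[\pi_j']$, where
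\begin{equation}\label{pis}
\begin{aligned}
|\pi_s|(\mathrm dv)&\le Ce^{ds}\,\E[q_{s,0}\mid h=v]^{1/2}p_{s^*}(v)\dd v\qquad(\text{for any choice of }\theta),\\
|\pi'_j|(\mathrm dv)&\le Cje^{-j}\mu_j(\mathrm dv)+Ce^{-cj^2}p_{j^*}(v)\dd v .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The estimates below are uniform for complex $\varphi$ in bounded subsets of finite dimensional spaces. Sums over $\LL_n$ of smooth functions are replaced by integrals using Poisson summation, with an error smaller than any power of $e^{-n}$.

The last exponential in \eqref{shift} is $1+O(e^{-n})$ in every $L^r$. The terms $\sigma_{j,x}$ are bounded and $\sum_x\E\|\sigma_{j,x}\|\le Cm_j$. H\"older's inequality with $r$ large and \eqref{taylork} then show that the $j$-th term of the series in \eqref{defFs} is $O(e^{-j/2})$.

To second order, the same exponential is $1+\nabla\varphi(x)\cdot W(w')+O(e^{-2n})$. We have $\E q_{n,x}\le n^Ce^{-\theta dn}$, so the error made in $\langle R_n\rangle_\varphi$ is at most
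\[
Ce^{-2n}\sum_x(\E\|\rho_{n,x}\|^2)^{1/2}\le n^Ce^{-2n+(1-\theta/2)dn}.
\]
This tends to $0$ because $d\le3$. Hence, for some entire functions $a_n$ and $a'_n$ (the latter vector valued),
\[
\langle R_n\rangle_\varphi(e_k)=\int e_k\big(a_n(\varphi)+a'_n(\varphi)\cdot\nabla\varphi\big)\dd x+o(1)=\int e_k\tilde F_n(\varphi)\dd x+o(1),
\]
where $\tilde F_n(y)=a_n(y)-2\pi ik\cdot\int_0^ya'_n$. We used that $C_n(e_k)=0$ for $k\ne0$ and $n$ large. The derivative of $\tilde F_n$ is a polynomial in $k$ of bounded degree.

The right side of \eqref{defFs} is therefore $\lim_n\int e_k(\tilde F_n-\sum_{s\le j<n}G_j)(\varphi)\dd x$. Taking $\varphi=y+\lambda e_{-k}$ and differentiating at $\lambda=0$, we see that the derivatives of $\tilde F_n-\sum_{s\le j<n}G_j$ converge locally uniformly. This defines $F^{(s)}$ up to a constant. For $k=0$ the constant is fixed by \eqref{defFs}. For $k\neq0$ it plays no role in \eqref{defFs}. We take $F^{(n_0)}(0)$ independent of $k$ and impose the recursion in $s$.

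Finally, for $V$ bounded and $(n,x)$-local, the derivative of $\langle V\rangle_{y+\lambda e_{-k}}$ at $\lambda=0$ is $\mathsf G_n[\E[VW(w_{-k});h\in\mathrm dv]](y)$. With $w_0$ in place of $w_{-k}$ this is $G_V'(y)$. So we can take
\begin{align*}
\pi_s(\mathrm dv)&=|\LL_s|\,\E[\rho_{s,0}(e_k)W(w_{-k});h\in\mathrm dv],\\
\pi'_j(\mathrm dv)&=|\LL_j|\,\E[\sigma_{j,0}(e_k)W(w_{-k})-\sigma_{j,0}[k]W(w_0);h\in\mathrm dv].
\end{align*}
The first bound in \eqref{pis} is Cauchy--Schwarz. For the second, use \eqref{taylork} and $\|w_{-k}-w_0\|_2\le Ce^{-j}$, and truncate the Gaussian factors at $j$ standard deviations.
\end{proof}

The series $\sum G_j$ may diverge, so we subtract its leading terms. Let $\nu_j^\pm$ be the restriction of $\nu_j$ to $I_j^\pm$, and let $\nu_j^0$ be the rest. Define
\[
T_j(y)=\sum_\pm e^{\pm\gc y}\int(1+\chi^\pm)\,\nu_j^\pm(\mathrm dv),\qquad\chi^\pm=\frac{y(v\mp\gc j^*)}{j^*}-\frac{y^2}{2j^*},
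\]
and
\begin{equation}\label{defF}
F=F^{(s)}+\sum_{j\ge s}(G_j-T_j)-\sum_{n_0\le j<s}T_j .
\end{equation}
The right side does not depend on $s$.

\begin{lemma}\label{lemgrowth}
The series in \eqref{defF} converges locally uniformly, and $F\in\mathcal E$.
\end{lemma}

\begin{proof}
Write $y=a+ib$. We use $|e^\chi-1-\chi|\le|\chi|^2e^{(\mathrm{Re}\chi)_+}$ for $\nu^\pm_j$, and \eqref{front} for $\nu_j^0$. For $|a|\le\frac34\gc j^*$ this gives
\begin{equation}\label{GT}
|G_j-T_j|(y)\le m_jj^{-2+o(1)}(1+|y|)^4\exp\Big(\gc|a|+\frac{(b^2-a^2)_+}{2j^*}+\frac{C|y|\log^2j}j\Big).
\end{equation}
The prefactors are summable, which proves convergence.

Now let $|y|$ be large and choose $s=\lceil|y|/\sqrt d\rceil$ in \eqref{defF}. Since $\sqrt d<\frac34\gc$, \eqref{GT} holds for all $j\ge s$ on a unit neighborhood of $y$. By Cauchy's formula and \eqref{pis}, the terms of $F'(y)$ other than $\mathsf G_s[\pi_s]$ add up to at most
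\[
\exp\big(\gc|a|+(b^2-a^2)_+/(2s)+o(|y|)\big).
\]
If $|b|\le|a|$ the main exponent is $\gc|a|$. Otherwise we use $\gc|a|\le ds/2+a^2/s$, and it is at most $ds/2+|y|^2/(2s)=\sqrt d|y|+O(1)$.

For any $\theta<1$, the density of $|\pi_s|$ is at most $s^Ce^{(1-\theta)ds/2}e^{\Lambda_s(v)/2}$. A Gaussian integration gives
\[
|\mathsf G_s[\pi_s](y)|\le s^C\exp\big((1-\theta)ds/2+ds/2+|y|^2/(2s)\big).
\]
Letting $\theta\to1$, we obtain \eqref{growth} for $F'$, hence for $F$.
\end{proof}

For $|a|>\frac34\gc j^*$ we have the trivial bound $|G_j(y)|\le Ce^{dj+b^2/(2j^*)}$. With \eqref{GT}, it bounds $|G_j-T_j|$ for $j\ge8t$ by a summable sequence times $e^{C|y|+|y|^2/(4t)}$. So \eqref{defF} can be Wick ordered term by term at any time $t\le s-C$, with convergence in $L^2(p_t)$.

\begin{lemma}\label{step1}
Along $\cT$, $\int e_k\wick{F^{(s(t))}}_t(X_t)\dd x\to\Phi(e_k)$ in probability.
\end{lemma}

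\begin{proof}
For $j\ge s=s(t)$ let $\delta_j=\E[\sigma_j\mid\cF_t](e_k)-\int e_k\wick{G_j}_t(X_t)\dd x$. The variable $\sigma_{j,x}$ is $(j,x')$-local, with a larger $R$, for each $x'$ in the lattice cell of $x$. We apply Lemma \ref{decouple} and average over $x'$. With \eqref{taylork}, this gives $\E|\delta_j|\le Cj^4e^{-(j-t)}$. Since also $|\delta_j|\le Ce^{dj}$, the series $\sum\delta_j$ converges in $L^r$ for some $r>1$. We claim that
\[
\int e_k\wick{F^{(s)}}_t(X_t)\dd x=\E[R_s\mid\cF_t](e_k)+\sum_{j\ge s}\delta_j .
\]
Indeed both sides are functions of $X_t$ in $L^r$. By \eqref{defFs} they have the same mean under every real shift $\varphi$, so they are equal. The series tends to $0$ in $L^1$, and Lemma \ref{step0} concludes.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $t\in\cT$ and $s=s(t)$. We show that
\begin{equation}\label{goal}
\int e_k[F]_t(X_t)\dd x+c_t^+Z^+(e_k)+c_t^-Z^-(e_k)\to\Phi(e_k),
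\end{equation}
where $c_t^\pm$, like $F$, is a polynomial in $k$ of bounded degree. Expanding these polynomials in monomials gives the theorem.

\medskip
\emph{Step 1: the reflections of $F^{(s)}$ are negligible.} Let $U=\wick{F^{(s)}}_t$. By \eqref{Gnu} and \eqref{pis}, $U'=U_1+U_2$ with $|U_1|\le Ce^{ds}$ and $\int|U_2|p_t\le e^{-s/2}$. Also $\int Up_t=F^{(s)}(0)=O(s^2)$. Integrating, we get
\[
|U(y)|\le Ce^{ds}(\sqrt t+|y|)+e^{-s/2}/p_t(y).
\]
On the event $|X_t(x)|\le b_t$, the modulus of the upper reflection has expectation
\[
\int_{b_t}^{3b_t}|U(y)|p_t(y)e^{2\ell(y-b_t)/t}\dd y\le t^C\big(e^{d(s-t)-\gc\ell}+e^{C\ell-s/2}\big)\to0 .
\]
The lower reflection is treated in the same way. By Lemma \ref{step1}, $\int e_k[F^{(s)}]_t(X_t)\dd x\to\Phi(e_k)$. It remains to study the two sums in \eqref{defF}.

\medskip
\emph{Step 2: reduction to one front and one wall.} Consider a unit mass at $v$ in $\nu_j$, and write $n=j^*$. The corresponding function in \eqref{Gnu} is positive with mean one. Its reflections have mean at most $e^{2\ell(|v|/n-\gc)}$. By \eqref{front}, the total contribution of the $\nu_j^0$ tends to $0$ in $L^1$. By symmetry we now consider only the $\nu_j^+$. Keeping $\ell$ fixed, set
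\[
z=z_u(x)=\gc u+\ell-X_u(x),\qquad\zeta=\gc n+\ell-v .
\]
At time $u\le t$, the contributions of the unit mass to $\wick{G_j}_u(X_u)$ and $\wick{T_j}_u(X_u)$ are
\begin{equation}\label{kernels}
M_u^{\gc}\,\frac{p_{n-u}(\zeta-z)}{p_n(\zeta-\ell)}\qquad\text{and}\qquad M_u^{\gc}\Big(1+\frac{u-(\zeta-z)^2+(\zeta-\ell)^2}{2n}\Big).
\end{equation}
For $j>2t$, the two factors of $M^{\gc}_u$ differ by at most $C\Theta^2/j^2$, where $\Theta=u+z^2+\zeta^2+\ell^2$. The lower reflection of a function $M_t^{\gc}f(z)$ has $L^1$ norm $e^{-4\gc\ell}\int|f(3\ell+z)|p_t(z)\dd z$. So all the lower reflections together have $L^1$ norm at most $t^Ce^{-4\gc\ell}\to0$.

Subtracting the upper reflection replaces $f(z)$ by $f(z)-f(-z)$. The second factor in \eqref{kernels} becomes $2z\zeta/n$. Thus the $\nu^+_j$ contribute
\[
\mathcal Y_t-c_t^+\int e_kz_tM_t^{\gc}\dd x
\]
to $\int e_k[F-F^{(s)}]_t(X_t)\dd x$. Here $c_t^+=\sum_{j<s}\int(2\zeta/n)\,\nu_j^+(\mathrm dv)$, so $|c_t^+|\le t^{o(1)}$, and
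\begin{gather*}
\mathcal Y_u=\int e_kM_u^{\gc}K_u(z_u)\dd x,\\
K_u(z)=\sum_{j\ge s}\int\Big(\frac{p_{n-u}(\zeta-z)-p_{n-u}(\zeta+z)}{p_n(\zeta-\ell)}-\frac{2z\zeta}n\Big)\nu_j^+(\mathrm dv).
\end{gather*}

\emph{Step 3: $\mathcal Y_t\to0$.} The function $K$ solves the backward heat equation, so $(\mathcal Y_u)_{u\le t}$ is a martingale. If $u\le 2n/3$, the integrand in $K_u$ is at most $C|z\zeta|\Theta/j^2$ and its $z$-derivative is at most $C|\zeta|\Theta/j^2$. Under the tilt by $M_u^{\gc}(x)$, the process $z_u(x)-\ell$ is a Brownian motion. Taking $u=\sqrt t$,
\[
\E|\mathcal Y_{\sqrt t}|\le t^{3/4}\sum_{j\ge s}m_jj^{-2+o(1)}\le t^{-1/4+o(1)} .
\]
For $j\le2t$ we use instead that $p_r(\zeta-z)-p_r(\zeta+z)$ vanishes at $z=0$ and has $z$-derivative at most $C|\zeta|r^{-3/2}$. By \eqref{good}, $\sum_{j=s}^{2t}m_j(j-u)^{-3/2}\le Ct^{1/10}(1+t-u)^{-1/2}$. Hence, for $u\le t$,
\begin{equation}\label{Kbound}
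|K_u(z)|+|K_u'(z)|\le t^{1/10+o(1)}(1+|z|)^3\Big(\frac t{1+t-u}\Big)^{1/2}.
\end{equation}
The increments of the field at time $u$ have range of dependence $e^{-u}$. So the bracket of $\mathcal Y$ grows at rate at most $Ce^{-du}\int(M_u^{\gc})^2(|K_u|+|K'_u|)^2(z_u)\dd x$. We have $e^{-du}M_u^{\gc}=e^{-\gc(z_u-\ell)}$, so tilting and the reflection principle give
\begin{equation}\label{bracket}
\E\big[e^{-du}M_u^{\gc}(x)^2(1+|z_u|)^6;\cA(u,x)\big]\le C\ell^6u^{-3/2}.
\end{equation}
With the barrier inserted, the expected bracket over $[\sqrt t,t]$ is at most
\[
t^{1/5+o(1)}\int_{\sqrt t}^tu^{-3/2}\frac t{1+t-u}\dd u\le t^{-1/20+o(1)}.
\]
A continuous martingale whose bracket is small in probability has small increments in probability. Hence $\mathcal Y_t\to0$.

\medskip
\emph{Step 4: the counterterm.} By Theorem \ref{thA}, the martingale $\int e_kz_uM_u^{\gc}\dd x$ converges to $Z^+(e_k)$ as $u\to\infty$. By \eqref{bracket}, its bracket after time $t$, with the barrier inserted, has mean at most $t^{-1/2+o(1)}$. Since $|c_t^+|\le t^{o(1)}$, we can replace its value at time $t$ by $Z^+(e_k)$. This proves \eqref{goal}.\qed

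\subsection{Proof of Theorem \ref{nowall}}

Adding a constant to the field preserves null sets. So Lemma \ref{step1} also holds with $\mathcal S^3$ applied to both sides. We have $\mathcal S^3T_j=0$, and the $\nu^0_j$ are negligible by \eqref{front}. On $M_t^{\gc}f(z)$, the operator $\mathcal S$ acts as a combination of first differences of $f$. With $r=j^*-t$, the image under $\mathcal S^3$ of the first term in \eqref{kernels} is thus at most
\[
CM_t^{\gc}\sqrt j\sup_{|a|\le3}|p_r'''(\zeta-z+a)|\le CM_t^{\gc}\sqrt j\,r^{-5/2}(1+|z|+|\zeta|)e^{-(z-\zeta)^2/(5r)}.
\]
The terms $j>2t$ contribute $t^{-1/2+o(1)}$ in $L^1$. On $\cA(t,x)$, the tilted density of $z_t$ is at most $C|z|t^{-3/2}$. So the terms $j\le2t$ contribute at most $t^{-1+o(1)}\sum_{j=s}^{2t}m_j/(j-t)$, which tends to $0$ by \eqref{good}.\qed

\subsection{Proof of Proposition \ref{converse}}

By Theorem \ref{thB} we only have to bound the reflections in \eqref{wallexp}. For $\gamma=\alpha+i\beta\in\Psub$ we have $|\beta|<\gc-|\alpha|$. On $\cA(t,x)$,
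\[
|M_t^{2\gc-\gamma}(x)|\le CM_t^{\gc}(x)\,e^{-((\gc-\alpha)^2-\beta^2)t/2}.
\]
The mean of the right side tends to $0$ uniformly on the contour. The other reflection is symmetric.\qed

\subsection{Proof of Theorem \ref{periodic}}

The fields listed are periodic. Conversely, let $\Phi$ be periodic. By Proposition \ref{key}(D) and $\|\sigma_n\|\le Ce^{dn}$, the sequence $R_n$ converges in $L^r$ for some $r>1$. Its limit is $\Phi$, by (C). The series $\sum T_j$ now converges, so $F^{(s)}\to F^\infty:=F+\sum T_j\in\mathcal E$. Letting $s\to\infty$ in \eqref{defFs} gives $\langle\Phi\rangle_\varphi(e_k)=\int e_kF^\infty(\varphi)\dd x$, and therefore
\[
\E[\Phi(e_k)\mid\cF_t]=\int e_k\wick{F^\infty}_t(X_t)\dd x .
\]
Taking $\varphi=y+\lambda e_{-k}$ shows that $(F^\infty)'$ is $a$-periodic, and that $F^\infty$ is $a$-periodic when $k=0$. By \eqref{growth} on vertical strips, $F^\infty$ is a linear function plus a trigonometric polynomial with frequencies $|\beta|\le\sqrt d$. Its coefficients are polynomials in $k$.

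The terms with $|\beta|<\sqrt d$ converge in $L^2$. If $\beta^2=d$, consider the martingale $N_t=bM_t^{i\beta}(e_k)+b'M_t^{-i\beta}(e_k)$. Since $|M_u^{i\beta}|^2=e^{du}$, its bracket is at most $Ct$. Since $\psi\ge0$, the mean of the bracket is at least $c(|b|^2+|b'|^2)t$ for large $t$. By the Burkholder--Davis--Gundy inequality, $N_t$ is bounded in $L^r$ only if $b=b'=0$.\qed

\section{Proof of Proposition \ref{key}}\label{sectrunc}

\subsection{The effect of local changes}

We use locality in the following form. Consider two fields whose laws are absolutely continuous with respect to that of $X$, and which agree outside a closed set. Then the difference of their images under $\Phi$ is supported in this set, and it depends only on the two fields in an arbitrary neighborhood of it. In particular, changes made in disjoint closed sets have additive effects. With a partition of unity, $\Phi$ extends to fields whose law is absolutely continuous only on balls of a given radius, and these properties persist.

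The only other information we have on $\Phi$ is its measurability. It implies, by approximation with $\cF_n$-measurable variables:
\begin{equation}\label{meas}
\begin{gathered}
\text{if $\tilde W$ is a white noise equal to $W$ up to time $n$, then}\\
\Phi(X)-\Phi(\tilde X)\to0\ \text{ in probability as $n\to\infty$, uniformly in the coupling.}
\end{gathered}
\end{equation}
We combine it with a standard fact, recalled in Appendix \ref{app}. For independent symmetric $H$-valued variables $V_i$ and small $\gep$,
\begin{equation}\label{sym}
\P\Big(\Big\|\sum V_i\Big\|>\gep\Big)\le\gep\quad\Longrightarrow\quad\sum\E\|V_i\|_*^2\le C\gep .
\end{equation}

Let $L=L_n=\lceil\log\log n\rceil$. Let $\tilde X_{n,\infty}$ be obtained by resampling the noise in $(n+L,\infty)\times B(x,3e^{-n-L})$, and set
\[
\Delta_{n,x}(\varphi)=\Phi(\varphi+X_{n,\infty})-\Phi(\varphi+\tilde X_{n,\infty}),\qquad Q_n(y)=\E\|\Delta_{n,x}(y)\|_*^2\quad(y\in\R).
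\]

\begin{lemma}\label{compare}
Let $\varphi,\varphi'$ be smooth and equal outside $B(x,2e^{-n-L})$. Assume that $\|\varphi-y\|_{(n+L)}$ and $\|\varphi'-y\|_{(n+L)}$ are at most $a$ on $B(x,6e^{-n-L})$. Then for $\theta<1$,
\begin{gather*}
Q_n(y)\le e^{Ca^2}\big(\E\|\Delta_{n,x}(\varphi)\|_*^2\big)^\theta,\\
\E\|\Phi(\varphi+X_{n,\infty})-\Phi(\varphi'+X_{n,\infty})\|_*^2\le4e^{Ca^2}Q_n(y)^\theta .
\end{gather*}
\end{lemma}

\begin{proof}
Apply Lemma \ref{fine} to a cutoff of $\varphi-y$. Shifting the original and the fresh noise by the resulting $w$ turns $\Delta_{n,x}(y)$ into $\Delta_{n,x}(\varphi)$, so \eqref{holder} compares them in both directions. Next, $\varphi'-\varphi$ is produced by a shift supported in the resampled region. Applied to the original noise only, it turns $\Delta_{n,x}(\varphi)$ into $\Phi(\varphi'+X_{n,\infty})-\Phi(\varphi+\tilde X_{n,\infty})$. Subtracting these two variables gives the second bound.
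\end{proof}

The next estimate is proved in Section \ref{secapriori}.

\begin{proposition}\label{apriori}
For $\varrho>1$, let $\eta_n^\circ=\max\big(1,\sup_ye^{\Lambda_n(y)}Q_n(y)^\varrho\big)$. Then $\sum_{n=s}^{2s}\eta^\circ_n\le s^{3/2+o(1)}$.
\end{proposition}

\subsection{Writing $\Phi$ as a sum of small local terms}

A partition of unity applied to the test function would give large terms which cancel. We instead build the field by local moves, starting from a reference configuration.

Let $\mathcal D_n$ be the partition of $\T$ into dyadic cubes of side $\gep_n\in(e^{-n}/2,e^{-n}]$. Fix a large power $P$ of two and let $\LL_n=P\gep_n\Z^d/\Z^d$. Two cubes of $\mathcal D_n$ are in the same \emph{class} if they differ by an element of $\LL_n$. The \emph{column} of $B\in\mathcal D_n$ is the noise in $(n,\infty)\times B$. Let $(\chi_b)_{b\in\mathcal D_{n+L}}$ be a smooth partition of unity, made of translates of a rescaled bump of radius at most $2e^{-n-L}$. Let $\omega_n$ be an $\LL_n$-periodic white noise on $(n,\infty)\times\T$. The $\omega_n$ are independent of each other and of $W$.

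A \emph{state} is a pair $(\varphi,\omega)$ formed by a smooth background and a noise after time $n$. It represents the field $\varphi+X[\omega]$. We go from $(0,\omega_n)$ to $(\varphi,\omega)$ in two stages.
\begin{itemize}
\item \emph{Column moves.} Class by class, replace the columns of $\omega_n$ by those of $\omega$.
\item \emph{Steps.} Class by class, add $\chi_b\varphi/n$ to the background. Repeat this $n$ times.
\end{itemize}
Each move is attached to the cube $B\in\mathcal D_n$ which contains its column or its cube $b$. Let $Y_B(\varphi,\omega)$ be the sum of the increments of $\Phi$ over the moves attached to $B$, and let $C_n=\Phi(X[\omega_n])$. Then
\begin{equation}\label{tele}
\Phi(\varphi+X[\omega])=C_n+\sum_{B\in\mathcal D_n}Y_B(\varphi,\omega).
\end{equation}
All the noises we use are white on windows smaller than a period, so these quantities are defined almost surely. The term $Y_B$ depends only on the state within distance $Ce^{-n}$ of $B$, where $C$ does not depend on $P$. For $P$ large the order within a class is irrelevant, and the construction is covariant under $\LL_n$. We write $Y_B=Y_B(X_n,W)$.

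To compare two consecutive levels, let $Y'_{B'}$, $B'\in\mathcal D_{n+1}$, be the terms of level $n+1$. They can be evaluated at any state of level $n$, by moving the layer $(n,n+1]$ of the noise into the background. Along the path from $(0,\omega_n)$ to $(X_n,W)$, let $J_{B,B'}$ be the sum of the increments of $Y'_{B'}$ over the moves attached to $B$. Let $J_{0,B'}=Y'_{B'}(0,\omega_n)$. Then $J_{B,B'}=0$ unless $B$ and $B'$ are within distance $Ce^{-n}$. By \eqref{tele} at level $n+1$,
\begin{equation}\label{refine}
\sum_{B'}J_{B,B'}=Y_B,\qquad J_{0,B'}+\sum_BJ_{B,B'}=Y'_{B'},\qquad\sum_{B'}J_{0,B'}=C_n-C_{n+1}.
\end{equation}

\begin{lemma}\label{envelope}
For almost every value of $(\omega_n)$ and every $\theta<1$, there is a sequence $\eta_n$ as in Proposition \ref{key}(B) such that each of the variables $V=Y_B$, $J_{B,B'}$, $J_{0,B'}$ located within $Re^{-n}/2$ of $x$ satisfies $\E[\|V\|_*^2\mid\cF_n]\le q_{n,x}$.
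\end{lemma}

\begin{proof}
We may assume $|h|\le\gc n$, since otherwise $q_{n,x}=1$. Fix $\theta'\in(\theta,1)$ and take $\varrho$ close to $1$.

Consider first the contribution of the steps of level $n$. It does not involve the reference noises, because the column part of $Y'_{B'}$ does not depend on the background. It is a signed sum of increments of $\Phi$ over steps of level $n$ or $n+1$. Their backgrounds are
\[
\alpha X_n\quad\text{or}\quad\alpha'(\alpha X_n+X_{n,n+1}),\qquad\alpha=\frac{i+\chi}n,\quad\alpha'=\frac{i'+\chi'}{n+1},
\]
where $\chi,\chi'$ are partial sums of the partitions of unity. We put $i'=n$ in the first case. There are $n^{o(1)}$ increments for each pair $(i,i')$.

Let $A'=A+\|X_{n,n+1}\|_{(n)}$. Lemma \ref{compare} applies with $a\le C(1+A'/\log n)$ and $|y|\le ii'|h|/n^2+CA'$. Averaging over $X_{n,n+1}$, each increment has conditional truncated second moment at most
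\[
\Xi\,\big((\eta^\circ_n+\eta^\circ_{n+1})e^{-\Lambda_n(ii'h/n^2)}\big)^{\theta'} .
\]
If $|h|\ge\gc n/2$, then $\Lambda_n(ii'h/n^2)-\Lambda_n(h)\ge c\max(n-i,n-i')$. Otherwise $n\le C\Lambda_n(h)$. In both cases Minkowski's inequality bounds the sum by $n^{o(1)}(1+\Lambda_n(h))^4$ times the term $i=i'=n$. Since $\eta_n^\circ\le n^2$, lowering $\theta'$ to $\theta$ absorbs the power of $\Lambda_n(h)$. This gives the claim with $\eta_n=n^{o(1)}(\eta_n^\circ+\eta^\circ_{n+1})$.

The remaining contributions do not depend on $X_n$. Each is a sum of $n^{1+o(1)}$ increments, which are steps with $\alpha=0$ or column moves. We show that, averaged over the reference noises, their truncated second moments are at most $e^{-\theta dn}$ for every $\theta<1$. For the steps this was just proved.

A column move has the law of the effect on $\Phi(X_{n,\infty})$ of resampling one column. Let $n_1=n-L_n$. The column lies in the region resampled in $\Delta_{n_1,x'}$, where $x'$ is the center of the cube. By the triangle inequality, its effect on $\Phi(X_{n_1,\infty})$ has truncated second moment at most $4Q_{n_1}(0)$. With probability at least $1/2$ we have $\|X_{n_1,n}\|_{(n)}\le\log n$ near $x'$. We remove this background by Lemma \ref{fine} and \eqref{holder}. This gives the bound $e^{C\log^2n}(8Q_{n_1}(0))^{\theta'}$, and Proposition \ref{apriori} applies.

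Up to translation there are boundedly many such contributions for each $n$. By Markov's inequality and Borel--Cantelli, for almost every $(\omega_n)$ the bound $e^{-\theta dn}$ holds for all $\theta<1$ and all large $n$. As $\Lambda_n\le dn$, this finishes the proof.
\end{proof}

From now on $(\omega_n)$ is fixed, so that $C_n$ and the $J_{0,B'}$ are deterministic. Given $\cF_n$, two variables of the above families are independent when their distance exceeds $Ce^{-n}$.

\subsection{A consistent truncation}

Let $\tau(v)=\vartheta(\|v\|^2)v$, where $\vartheta$ is smooth, compactly supported and equal to $1$ on $[0,1]$. Applying $\tau$ to each $Y_B$ would produce errors of order $q_{n,x}$ between consecutive levels, which is too large. Instead, for a family $(V_i)$ and a finite set $I$ of indices, we put
\[
g(I)=\sum_{I'\subset I}(-1)^{|I\setminus I'|}\,\tau\Big(\sum_{i\in I'}V_i\Big),\qquad\text{so that}\quad\sum_{I'\subset I}g(I')=\tau\Big(\sum_{i\in I}V_i\Big).
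\]
We only use sets of bounded size. We have $\|g(I)\|\le C\sum_{i\in I}\|V_i\|_*$. The first two derivatives of $\tau$ are bounded and $\tau$ is linear on the unit ball. Hence, for distinct $i,j\in I$,
\[
\|g(I)\|\le C\|V_i\|_*\|V_j\|_*\mathbf 1\{\max_{l\in I}\|V_l\|>1/|I|\}.
\]
Suppose that the $V_i$ satisfy the bound of Lemma \ref{envelope} and that two of them are independent given $\cF_n$. Then Cauchy--Schwarz gives
\begin{equation}\label{cubic}
\E[\|g(I)\|\mid\cF_n]\le Cq_{n,x}^{3/2}.
\end{equation}

Call $I\subset\mathcal D_n$ \emph{small} if the centers of its cubes are within distance $re^{-n}$ of each other. Here $r$ is a large constant, and $R$ is chosen much larger than $r$ and $P$. For the family $(Y_B)$ we define
\[
R_n=C_n+\sum_{I\text{ small}}g(I).
\]

\begin{proof}[Proof of (A), (B) and (D)]
Assign each small set to a nearby point of $\LL_n$ in a covariant way. This defines $\rho_{n,x}$, with the required properties.

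Suppose that a family is regrouped by a map $\pi$, that is, $\bar V_j=\sum_{\pi(i)=j}V_i$. M\"obius inversion gives $\bar g(\bar I)=\sum_{I:\pi(I)=\bar I}g(I)$. By \eqref{refine}, both $R_n-C_n$ and $R_{n+1}-C_{n+1}$ are therefore sums of terms $g(I)$ for the common family $J$, over sets of diameter $O(e^{-n})$.

The singletons $\{(0,B')\}$ occur only in the second sum. As $\|J_{0,B'}\|\le1$, they contribute exactly $C_n-C_{n+1}$. Consider any other set which occurs in only one of the sums. Either it has at least two members and one of them is deterministic, or one of its two images is not small. For $r$ large, in both cases it has two members which are independent given $\cF_n$. So $R_{n+1}-R_n$ is a signed sum of terms satisfying \eqref{cubic}. Assigning them to points of $\LL_n$ defines $\sigma_{n,x}$. This proves (A) and (B).

If $\Phi$ is periodic, so is $Q_n$. Proposition \ref{apriori} then gives $\sup_yQ_n(y)\le e^{-\theta dn}$ for every $\theta<1$ and $n$ large. The proof of Lemma \ref{envelope} shows that $q_{n,x}$ can be replaced by $\Xi e^{-\theta dn}$ on $\{|h|\le2\gc n\}$. The complement has probability at most $2e^{-4dn}$. Taking $\theta=9/10$ proves (D).
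\end{proof}

\begin{proof}[Proof of (C)]
Let $\mathcal V_B$ be the set of cubes within distance $10re^{-n}$ of $B$. Call $B$ \emph{hot} if $\|Y_B\|>1/(4|\mathcal V_B|)$. Resample all the columns on which $Y_B$ depends. Let $\Delta_B$ be the resulting change of $\Phi$, and let $Y^{(B)}$ be the new family. Given $\cF_n$, this family is independent of $Y_B$, and it agrees with $Y$ outside $\mathcal V_B$. With probability tending to one:
\begin{itemize}
\item[(a)] no two hot cubes have their distance in $(re^{-n},100re^{-n}]$;
\item[(b)] if $B$ is hot, then no cube of $\mathcal V_B$ is hot for $Y^{(B)}$;
\item[(c)] $\|\Delta_B\|\le1/2$ for all $B$.
\end{itemize}
Indeed, by independence, (a) and (b) fail with conditional probability at most $C\sum_xq_{n,x}^2$. For (c), split $\mathcal D_n$ into boundedly many sparse subsets. Within one of them the $\Delta_B$ are independent and symmetric given $\cF_n$, and their sum is the effect of a simultaneous resampling. So \eqref{meas} and \eqref{sym} apply.

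By (a), the hot cubes form clusters of diameter at most $re^{-n}$, at mutual distances larger than $100re^{-n}$. Pick one cube $B$ in each cluster. By (b) and (c),
\[
\Big\|\sum_{B''\in\mathcal V_B}Y_{B''}\Big\|\le\|\Delta_B\|+\sum_{B''\in\mathcal V_B}\|Y^{(B)}_{B''}\|\le1 .
\]
Hence $\sum_{I\subset\mathcal V_B}g(I)=\sum_{B''\in\mathcal V_B}Y_{B''}$. A small set which lies in none of these $\mathcal V_B$ has no hot cube. For such a set, $g(I)=Y_{B''}$ if $I=\{B''\}$, and $g(I)=0$ if $|I|\ge2$. With \eqref{tele} we obtain
\[
\Phi-R_n=\sum_{\text{clusters}}\ \sum_{I\subset\mathcal V_B\text{ not small}}g(I).
\]
By \eqref{cubic}, the norm of the right side is bounded by a variable with conditional mean $C\sum_xq^{3/2}_{n,x}$. Thus $R_n\to\Phi$.

It follows that \eqref{meas} also holds for $R_n$ along our sequence. Let $\Delta'_B$ be the change of $R_n$ when the column of $B$ is resampled. These variables are uniformly bounded. Within a sparse subset they are additive, and independent and symmetric given $\cF_n$. By \eqref{sym}, $\sum_B\E[\|\Delta'_B\|^2\mid\cF_n]\to0$ in probability. By the Efron--Stein inequality, this sum bounds the conditional variance of $R_n$. So $R_n-\E[R_n\mid\cF_n]\to0$.
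\end{proof}

\section{Proof of Proposition \ref{apriori}}\label{secapriori}

If $Q_n(y)$ were too large, resampling the noise below all the boxes of height $y$ would change $\Phi$, contradicting \eqref{meas}. To obtain a bound summed over $n$, we resample at many times at once.

\subsection{Reduction to a counting statement}

Let $\gamma\in[0,\gc]$, $\kappa=d-\gamma^2/2$, $z\ge0$, and let $\cN\subset[s,2s]$ be a set of integers. We consider two cases.
\begin{itemize}
\item \emph{Bulk:} $\cN=\{s\}$, $z=0$ and $\kappa s\ge\log^2s$.
\item \emph{Front:} $\gamma=\gc$, $z\le3\log^2s$, and the gaps of $\cN$ are at least $\log^3s$.
\end{itemize}
Set $\bar N=|\cN|\,e^{\kappa s+\gamma z}s^{-3/2}$.

\begin{lemma}\label{count}
Let $\varrho'>1$, $\delta>0$, and let $s$ be large. In both cases, if $\bar N\ge s^\delta$ and $\gamma n-y_n\in[z,z+1]$ for $n\in\cN$, then $\bar N\min_{n\in\cN}Q_n(y_n)^{\varrho'}\le1$.
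\end{lemma}

\begin{proof}[Proof of Proposition \ref{apriori} from Lemma \ref{count}]
Considering also $\Phi(-X)$, we may restrict to $y\ge0$. If $\Lambda_n(y)\ge\log^2n$, the bulk case with $\gamma=y/n$ gives $Q_n(y)^{\varrho'}\le n^{3/2}e^{-\Lambda_n(y)}$. Taking $\varrho'<\varrho$, we get $e^{\Lambda_n(y)}Q_n(y)^\varrho\le1$. The same bound is trivial if $\Lambda_n(y)\le0$.

For each $n\in[s,2s]$ with $\eta^\circ_n>2$, we can thus choose $y_n=\gc n-z_n$ with $0\le z_n\le3\log^2s$ and $\eta^\circ_n\le2e^{\gc z_n}Q_n(y_n)^\varrho$. Sort these $n$ according to $\lfloor z_n\rfloor$, $\lfloor\log Q_n(y_n)\rfloor$ and $n$ modulo $\lceil\log^3s\rceil$. This gives $s^{o(1)}$ sets $\cN$. On each of them, $\sum\eta_n^\circ\le Cs^{3/2}\bar N\min Q_n(y_n)^\varrho\le Cs^{3/2+\delta}$ by the front case.
\end{proof}

\subsection{Proof of Lemma \ref{count}}

A \emph{site} is a pair $(n,x)$ with $n\in\cN$ and $x$ in a lattice of mesh between $3e^{-n}$ and $6e^{-n}$. Let $\zeta_u(x)=\gamma u-X_u(x)$. Put $f_u=-1$ for $u\le s/2$ and $f_u=z-1$ for $u>s/2$. A site is \emph{admissible} if
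\[
\zeta_u(x)\ge f_u\ \text{ for all }u\le n,\qquad\zeta_n(x)\in[z,z+1].
\]
Let $N$ be the number of admissible sites.

\medskip
\emph{First moment.} Under the tilt $\P^x$ by $M^\gamma(x)$, the process $\zeta(x)$ is a Brownian motion. We use the usual ballot estimates, which follow from the reflection principle. Under $\P^x$, the site is admissible with probability of order $s^{-3/2}$. Starting from $\zeta_j=a\ge f_j$, the remaining constraints hold with probability at most $C(1+a-f_j)(1+n-j)^{-3/2}$. Undoing the tilt gives $c\bar N\le\E N\le C\bar N$.

\medskip
\emph{Second moment.} For two sites $(n,x)$ and $(n',x')$, let $j=\min(n,n',\lceil\log(1/|x-x'|)\rceil)$. Given $\cF_j$, the two admissibility events are independent. For given $n,n',j$ there are at most $Ce^{d(n+n'-j)}$ pairs. We apply the ballot bound after time $j$ and tilt at $x$ up to time $j$. These pairs contribute at most
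\begin{equation}\label{pair}
\frac{Ce^{\kappa(n+n'-j)+2\gamma z-\gamma f_j}}{(1+n-j)^{3/2}(1+n'-j)^{3/2}}\ \E^x\big[(1+a)(1+a')e^{-\gamma a'};\ a'\ge0,\ \zeta_u(x)\ge f_u\ \forall u\le j\big],
\end{equation}
where $a=\zeta_j(x)-f_j$ and $a'=\zeta_j(x')-f_j$. The difference $a'-a$ is Gaussian with bounded mean and variance.

If $\gamma\ge\gc/2$, the integrand is at most $Ce^{-ca}e^{C|a'-a|}$. By H\"older's inequality and the ballot bounds, the expectation is at most $C(1+j)^{-5/4}$ for $j\le s/2$, and at most $Cs^{-3/2+\delta}$ for $j>s/2$. If $\gamma<\gc/2$, it is at most $C(1+j)$, while $\kappa\ge3d/4$.

In all cases the sum of \eqref{pair} over $n,n'$ and $j\le s/2$ is at most $C\bar N^2$. The sum over $j>s/2$ is at most $Cs^\delta\bar N$ in the front case, and at most $s^Ce^{-\kappa s/2}\bar N^2$ in the bulk case. Hence $\E N^2\le C\bar N^2$, and $\P(N\ge c\bar N)\ge c$.

\medskip
\emph{A stopping set.} Call an admissible site $(n,x)$ \emph{selected} if $A_{n,x}\le\log s$ and $\zeta_{n'}(x)>z+3\log s$ for all $n'\in\cN$ with $n'<n$. The tilt moves $X_n-h$ by a function of bounded norm $\|\cdot\|_{(n)}$, so $\P^x(A_{n,x}>\log s)=s^{-\infty}$. By the ballot bounds, the $\P^x$-probability that the site is admissible and violates the second condition is at most
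\[
Cs^{-3/2}\log^3s\sum_{n'\in\cN,\ n'<n}(n-n')^{-3/2}=o(s^{-3/2}).
\]
So the set $\mathcal L$ of selected sites has at least $c\bar N$ elements with probability at least $c$.

Let $(n,x)$ be selected, $n'>n$ and $|x'-x|\le2e^{-n}$. Then $\zeta_n(x')\le z+1+2\log s$, so $(n',x')$ is not selected. Consequently the regions $\mathcal U_{n,x}=(n,\infty)\times B(x,e^{-n})$, $(n,x)\in\mathcal L$, are disjoint. The selection of a site which is not excluded in this way does not depend on the noise in $\mathcal U_{n,x}$. It follows that, for each possible value $\mathcal L_0$, the event $\{\mathcal L=\mathcal L_0\}$ depends only on the noise outside the regions attached to $\mathcal L_0$.

Now resample the noise as in $\Delta_{n,x}$, at all the sites of $\mathcal L$. By the last property the result is a white noise, and it equals $W$ up to time $s$. The change of $\Phi$ is $\sum_{\mathcal L}\Delta_{n,x}(X_n)$. Given $\mathcal L$ and the noise outside the regions, these terms are independent and symmetric. By \eqref{meas} and \eqref{sym}, the sum of their conditional truncated second moments tends to $0$ in probability, uniformly in the parameters.

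At a selected site, $\|X_n-y_n\|_{(n+L)}\le C$ on $B(x,6e^{-n-L})$. By Lemma \ref{compare}, each of these moments is therefore at least $cQ_n(y_n)^{\varrho'}$. Hence $\bar N\min_nQ_n(y_n)^{\varrho'}\to0$.\qed

\appendix

\section{Proofs of the Gaussian lemmas}\label{app}

\subsection*{Existence of $\psi$}
Take a radial Gevrey bump $\psi_0\ge0$ with small support and $|\hat\psi_0(\xi)|\le Ce^{-|\xi|^{2/3}}$. Let $\psi_1$ be the stable density with $\hat\psi_1(\xi)=e^{-|\xi|^{1/2}}$, and let $\psi=c(\psi_0*\psi_0)\psi_1$. Then $\hat\psi$ is proportional to $\hat\psi_0^2*\hat\psi_1$, and \eqref{psi} follows from the subadditivity of $|\xi|^{1/2}$.

\subsection*{Proof of Lemma \ref{fine}}
By scaling we take $n=0$ and work on $\R^d$. Let $\Psi_j=\hat\psi(0)^{-1}\int_j^{j+1}e^{du/2}\psi_u\dd u$. It is an even probability density and $0\le1-\hat\Psi_j(\xi)\le\min(1,Ce^{-2j}|\xi|^2)$. Put $g_0=g$ and $g_{j+1}=g_j-\Psi_j*g_j$. Then $g_j$ is supported in $B(x,r+1)$ and $\|g_j\|_2\le C_re^{-2j}\|g\|_{(0)}$, so that $g=\sum_j\Psi_j*g_j$. Take $w(u,\cdot)=e^{du/2}g_j/\hat\psi(0)$ for $u\in(j,j+1]$. The bound on $\|w\|_2$ holds because $d<4$.\qed

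\subsection*{Proof of Lemma \ref{height}}
For a unit time interval $I\subset(n-2,n]$, let
\[
w^I_k(u,x')=\frac{e^{du/2}e_k(x')}{\hat\psi(2\pi ke^{-u})}\,\mathbf 1\{u\in I,\ |x'-x|\le(R+1)e^{-n}\}.
\]
Then $X[w_k^I]=e_k$ on $\BB_{n,x}$. We take $w_k=w_k^{(n-2,n-1]}$, whose expansion follows from Taylor's formula.

Now let $I=(n-1,n]$ and $\xi=2\pi ke^{-n}$. By \eqref{psi}, $\|w^I_k-e_k(x)w^I_0\|_2\le C|\xi|e^{2|\xi|^{1/2}}$. For $t\le n-3$ put $w^{(t)}=\sum_k\hat X_t(k)(w^I_k-e_k(x)w^I_0)$. We have $\E|\hat X_t(k)|^2=\int_0^te^{-du}\hat\psi(2\pi ke^{-u})^2\dd u$. Using \eqref{psi} again and $4e^{-3/2}<2$, we get
\begin{equation}\label{wt}
X[w^{(t)}]=X_t-X_t(x)\ \text{ on }\BB_{n,x},\qquad\E\|w^{(t)}\|_2^2\le Ce^{-2(n-t)}.
\end{equation}
Take $t=n-3$ and $\bar w=\E[X_t(x)w^{(t)}]$. Splitting $X_t(x)$ into unit increments and using \eqref{wt} shows that $\|\bar w\|_2\le C$. The variable $X_t(x)-W(\bar w)$ has variance $t+\|\bar w\|_2^2$, and its covariance with $X_n(x')$ equals $t$ for all $x'\in\BB_{n,x}$. Set
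\[
h=\frac{t\,(X_t(x)-W(\bar w))}{t+\|\bar w\|_2^2}.
\]
Then $\mathrm{Cov}(h,X_n(x'))=\mathrm{Var}(h)=n^*\in[n-C,n]$. Thus $X_n-h$ is independent of $h$ on the ball, with variance $n-n^*\le C$. Its rescaled derivatives of each order also have bounded variance, which gives the tail bound for $A$. Finally, $h$ does not involve the noise in the layer $(n-2,n-1]$, so it is independent of $W(w_k)$.\qed

\subsection*{Proof of Lemma \ref{decouple}}
Choose $t_1=t+C$ with $t_1^*>t$. Let $v(y)$ be the mean of $V$ when $X_n$ is replaced by $y+X_{t_1,n}$, and let $w=w^{(t_1)}$. By \eqref{wt} and the Cameron--Martin formula,
\[
v(X_{t_1}(x))=\E\big[Ve^{-W(w)-\|w\|_2^2/2}\mid\cF_{t_1}\big].
\]
Outside an event of probability $Ce^{-cn^2}$, under both the original and the tilted measure, $\|w\|_2+|W(w)|\le Cn^2e^{-(n-t)}$. So $D=\E[V\mid\cF_{t_1}]-v(X_{t_1}(x))$ satisfies the bound of the lemma in $L^1$. The variable $D$ is bounded and $(t_1,x)$-local, and $G_V=p_{t_1}*v+G_D$. Hence
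\[
\E[V\mid\cF_t]-\wick{G_V}_t(X_t(x))=\E[D\mid\cF_t]-\wick{G_D}_t(X_t(x)).
\]
By \eqref{Gnu}, each term on the right has $L^1$ norm at most $\E|D|$.\qed

\subsection*{Proof of \eqref{sym}}
Insert independent random signs. The Paley--Zygmund inequality, applied given the $V_i$, yields $\P(\sum\|V_i\|^2>2\gep^2)\le C\gep$. Therefore
\[
1-C\gep\le\E e^{-\sum\|V_i\|_*^2}\le\exp\Big(-\frac12\sum\E\|V_i\|_*^2\Big),
\]
which is the claim.\qed

\end{document}
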